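\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\CC}{{\cal C}}
\newcommand{\DD}{{\cal D}}
\newcommand{\GG}{{\cal G}}
\newcommand{\HH}{{\cal H}}
\newcommand{\LL}{{\cal L}}
\newcommand{\PP}{{\cal P}}
\newcommand{\dd}{{\textup d}}
\newcommand{\supp}{\mathop{\rm supp}\nolimits}
\newcommand{\Int}{\mathop{\rm int}\nolimits}

\theoremstyle{plain}
\newtheorem*{mt}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Exponential mixing for dynamical systems driven by deterministic chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study finite-dimensional systems driven by a stationary noise generated by an expanding map. The past of such a noise determines its future, so the known mixing criteria, which require conditional densities, do not apply. We prove that a non-degenerate system which is mixing under independent forcing is exponentially mixing when the forcing is produced by the map $\omega\mapsto N\omega$ with large~$N$. We then consider slow systems coupled to a fixed expanding map. If the diffusion matrix is non-degenerate, almost every trajectory is described by one of finitely many smooth invariant measures. Under a controllability condition, this measure is unique and exponentially mixing. The dimension of the system and the signs of its Lyapunov exponents are arbitrary.
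\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}
The large-time behaviour of the system
\begin{equation}\label{RDS}
u_k=S(u_{k-1},\eta_k),\quad k\ge1,\qquad u_0=u,
\end{equation}
is a classical subject when the random variables~$\eta_k$ are independent; see~\cite{MT93}. A general theory for stationary noises is recent. Kuksin and Shirikyan~\cite{KS25} proved exponential mixing for dissipative controllable systems, and showed in~\cite{KS26} that, in finite dimension, the convergence holds in total variation. Gao and Kuksin~\cite{GK26} enlarged the class of admissible noises; see also the survey~\cite{Kuk26}. These works assume that the conditional law of~$\eta_{k+1}$, given the past, has a density in the controlling directions. This is what allows one to bring two close trajectories together by a small shift of the noise. It also excludes a basic source of stationary forcing, namely, another dynamical system.

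In this paper we treat noises of that kind. Let~$T$ be a smooth expanding map of the torus~$\T^m$, let~$\omega$ be distributed according to its smooth invariant measure, and let
\begin{equation}\label{noise}
\eta_k=T^{k-1}\omega.
\end{equation}
An observable of~$T^{k-1}\omega$ can be absorbed into~$S$. The noise~\eqref{noise} is a stationary Markov process of finite entropy whose transition probabilities are Dirac masses. The Markovian reduction of~\cite{KS26} turns~\eqref{RDS} into the deterministic map
\begin{equation}\label{skew}
F(\omega,u)=\bigl(T\omega,S(u,\omega)\bigr).
\end{equation}
Mixing for~\eqref{RDS} thus becomes a case of Palis' problem on the finiteness of physical measures~\cite{Pal00}, for a map whose central direction has dimension $d=\dim u$.

For partially hyperbolic maps, that problem is understood when the central Lyapunov exponents have a definite sign~\cite{BV00,ABV00}, and for generic endomorphisms of surfaces~\cite{Tsu05}. Spectral results are available for extensions by compact groups~\cite{Dol02,Fau11}, for affine contracting fibres~\cite{AGT06}, and for classes of maps with $m=d=1$~\cite{Zha18,CL22}. For fast--slow maps with $m=d=1$, exponential mixing with explicit rates was proved by De Simoi and Liverani~\cite{DL16} when the central exponent is negative, and in~\cite{DFF24} when it is positive. For general fibres and a strongly expanding~$T$, Giulietti, Marmi, and Tanzi~\cite{GMT22} proved that correlations decay up to a small error, which does not vanish as time grows. To our knowledge, for general nonlinear fibres of dimension $d\ge2$, neither finiteness nor mixing was known in these regimes without an assumption on the central exponents.

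Our results can be summarised as follows; exact formulations are given in Theorems~\ref{t-fast} and~\ref{t-slow}.

\begin{mt}
{\bf(A)} Let $T\omega=N\omega$, and let the maps $S(\cdot,\omega)$ be smooth, invertible, and depend on~$\omega$ in a non-degenerate way. Suppose that~\eqref{RDS} is mixing when the~$\eta_k$ are independent and uniformly distributed on~$\T^m$. Then, for any sufficiently large~$N$, there is a measure~$\mu$ with a regular density such that, for the noise~\eqref{noise} and every initial state~$u$,
$$
\|\DD(u_k)-\mu\|_L^*\le Ce^{-\gamma k},\quad k\ge0.
$$
If~$u$ is independent of~$\omega$ and has a density of positive Sobolev regularity, the convergence is exponential in total variation.

{\bf(B)} Let $S(u,\omega)=u+\e v(\omega,u)$, and let~$T$ be any expanding map, which may depend on~$u$. If the diffusion matrix of~$v$ is non-degenerate and~$\e$ is small, then the system has finitely many physical measures. They have regular densities, and their basins cover almost every point. If~$u$ ranges over a torus and can drift in every direction, then the physical measure is unique and the convergences in~{\rm(A)} hold.
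\end{mt}

In particular, a system of the type studied in~\cite{KS26} stays exponentially mixing when its noise is replaced by $\sin(N^k\omega)$; see Corollary~\ref{c-KS}.

The proof has two parts. The first is a spectral gap for the transfer operator of~$F$. The unstable manifolds that pass through a point and correspond to different pasts are mostly transversal, so the oscillations they carry are almost orthogonal. This mechanism is due to Tsujii~\cite{Tsu05,Tsu08}. We use it in the pseudodifferential form found by Faure~\cite{Fau11} for circle extensions, on anisotropic spaces of the type introduced by Baladi and Tsujii~\cite{BT07}. We apply it with both positive and negative Sobolev order. The positive order gives regular densities, and the negative order gives convergence from every initial state. The second part is uniqueness, which we obtain without any coupling. We show that the peripheral eigenfunctions form a compact family as $N\to\infty$ or, after rescaling, as $\e\to0$, and we identify their limits.

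Let us also state what is not proved. We do not estimate the dependence of~$C$ and~$\gamma$ on~$N$ or~$\e$, so the rates of~\cite{DL16,DFF24} are not recovered. For a deterministic initial state we do not claim convergence in total variation; it is false when $m<d$, since~$\DD(u_k)$ is then singular for every~$k$. Invertible hyperbolic noises and infinite-dimensional phase spaces are not considered.

Section~\ref{s1} contains a general criterion and its application to~(A). The criterion is proved in Section~\ref{s2}, and~(B) is established in Section~\ref{s3}. The appendix gives an estimate for images of distributions under smooth maps.

\subsection*{Notation}
We set $\T=\R/2\pi\Z$ and write~$\ell$ for the normalised Lebesgue measure on~$\T^m$. The law of a random variable~$\zeta$ is~$\DD(\zeta)$, and~$\PP(Z)$ is the set of probability measures on~$Z$. The total variation and dual-Lipschitz norms are $\|\cdot\|_{\rm var}$ and $\|\cdot\|_L^*$. The image of a measure or a distribution under a map~$F$ is denoted by~$F_*$, and measures are identified with their densities. We write $\|\cdot\|_t$ for the norm of the Sobolev space~$H^t$, and $b(D)$ for the Fourier multiplier with symbol~$b(\theta)$. Finally, $\langle\theta\rangle=(1+|\theta|^2)^{1/2}$. Smooth means~$C^\infty$.

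\section{Dynamical systems driven by a deterministic noise}\label{s1}

\subsection{A class of dynamical systems}
Let~$Y$ be~$\R^d$ or a flat torus $\R^d/L\Z^d$, and let $X\subset Y$ be compact; the case $X=Y$ is allowed for a torus. Put $M=\T^m\times Y$ and $Z=\T^m\times X$. Let~$F$ be a smooth map from a neighbourhood of~$Z$ to~$M$ such that
$$
\det DF\ne0,\qquad F(Z)\subset\Int Z.
$$
The main example is~\eqref{skew}, but the first component of~$F$ may also depend on~$u$. Only a neighbourhood of~$X$ plays a role, so in Sections~\ref{s1} and~\ref{s2} we assume without loss of generality that~$Y$ is a torus.

Covectors are written as $\theta=(\kappa,\xi)\in\R^m\times\R^d$. For $y\in Z$ and $n\ge1$, let
$$
\theta_y^n=(\kappa_y^n,\xi_y^n)=DF^n(y)^*\theta
$$
be the pull-back of~$\theta$ from~$F^n(y)$ to~$y$. We fix a number $s>(m+d)/2$ and impose two hypotheses.

\begin{description}\sl
\item[Partial hyperbolicity.] There are $a>0$ and $\lambda>1$ such that, for $y\in Z$ and $\theta\ne0$ with $|\kappa|\ge a|\xi|$, we have $|\kappa_y^1|>a|\xi_y^1|$ and $|\kappa_y^1|\ge\lambda|\kappa|$.
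\end{description}
Thus, a covector lying outside the cone $\CC=\{\theta\ne0:|\kappa|\le a|\xi|\}$ is expanded by the pull-back and never enters~$\CC$. The weight of the pasts along which a covector stays in~$\CC$ is measured by
\begin{equation}\label{Wn}
W_n=\sup_{x\in Z,\ \theta\in\CC}\ \sum_{y}\frac1{|\det DF^n(y)|}
\max\biggl(\frac{|\xi_y^n|}{|\xi|},\frac{|\xi|}{|\xi_y^n|}\biggr)^{2s},
\end{equation}
where the sum is over all $y\in Z$ such that $F^n(y)=x$ and $\theta_y^n\in\CC$.
\begin{description}\sl
\item[Transversality.] There is $n\ge1$ such that $W_n<1$.
\end{description}

\begin{proposition}\label{p-open}
Under Partial hyperbolicity, $W_{n+n'}\le W_nW_{n'}$. If $F_j\to F$ in~$C^1$ near~$Z$, and the compact sets~$X_j$ decrease to~$X$, then
$$
\limsup_{j\to\infty}W_n(F_j,X_j)\le W_n(F,X).
$$
In particular, both hypotheses persist under $C^1$-small perturbations of~$F$ and small enlargements of~$X$.
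\end{proposition}

\begin{proof}
If a pull-back of~$\theta$ belongs to~$\CC$, then so do all the intermediate pull-backs. This gives the first inequality. For the second, take points~$x_j$ and unit covectors~$\theta_j$ that almost realise the supremum, and assume that they converge to~$x$ and~$\theta$. Any limit of points counted in the sums for $(F_j,x_j,\theta_j)$ is counted in the sum for $(F,x,\theta)$, and the corresponding terms converge. Distinct points have distinct limits, because the maps~$F_j^n$ are injective on balls of a fixed radius.
\end{proof}

\subsection{Main result and scheme of its proof}

\begin{theorem}\label{t-main}
Suppose that Partial hyperbolicity and Transversality hold. Then there are measures $\mu_1,\dots,\mu_q\in\PP(Z)$, permuted by~$F_*$, with densities $\rho_i\in H^s(M)\subset C(M)$, such that the open sets $U_i=\{\rho_i>0\}$ are disjoint and the following is true.
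\begin{itemize}
\item[\bf(a)] Let $\nu=\nu_0\otimes\delta_u$, where $\nu_0\in\PP(\T^m)$ has a smooth density and $u\in X$. Then there is a convex combination~$\bar\nu$ of the measures~$\mu_i$ such that
\begin{equation}\label{conv-L}
\|F_*^k\nu-F_*^k\bar\nu\|_L^*\le Ce^{-\gamma k},\quad k\ge0,
\end{equation}
where $C,\gamma>0$ do not depend on~$u$.
\item[\bf(b)] Let $\nu\in\PP(Z)$ have a density~$\rho$. Then there is a convex combination~$\bar\nu$ of the~$\mu_i$ such that $\|F_*^k\nu-F_*^k\bar\nu\|_{\rm var}\to0$. If $\rho\in H^\beta(M)$ with $\beta>0$, then
\begin{equation}\label{conv-var}
\|F_*^k\nu-F_*^k\bar\nu\|_{\rm var}\le C_\beta\|\rho\|_\beta\,e^{-\gamma_\beta k},\quad k\ge0,
\end{equation}
where $C_\beta,\gamma_\beta>0$.
\end{itemize}
\end{theorem}

We say that~$F$ is {\it exponentially mixing\/} if these conclusions hold with $q=1$. In that case $F_*^k\bar\nu=\mu_1$. Since the segment $[u_k,\dots,u_{k+n}]$ is a smooth function of~$F^k(\omega,u)$, its law converges at the same rates.

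If $F_*\mu_i=\mu_j$, then $\rho_j(F(y))\ge\rho_i(y)/|\det DF(y)|$, so that
\begin{equation}\label{forward}
F(U_i)\subset U_j.
\end{equation}
By~(b), almost every point of~$Z$ eventually enters one of the sets~$U_i$. Applying~(b) to measures $\nu\ll\mu_i$, we see that each~$\mu_i$ is mixing for an iterate of~$F$. Hence the averages of the~$\mu_i$ over the cycles of the permutation are physical measures, and their basins cover almost all of~$Z$.

Theorem~\ref{t-main} is proved in Section~\ref{s2}. We let~$F_*$ act on distributions that have regularity~$H^{\pm s}$ in the directions of~$\CC$ and are much smoother in the other directions. High frequencies outside~$\CC$ are damped by the expansion, and those inside~$\CC$ are damped by transversality. The measures~$\mu_i$ are then read off from the peripheral spectrum.

\subsection{Application}
Let $S(u,\omega)\in Y$ be a smooth map defined near $X\times\T^m$. We assume that $S(X\times\T^m)\subset\Int X$, that $\det D_uS\ne0$, and that each map $S(\cdot,\omega)$ is injective on~$X$. For an integer $N\ge2$, we set
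$$
F_N(\omega,u)=\bigl(N\omega,S(u,\omega)\bigr).
$$
Given $u\in X$, $\theta=(\kappa,\xi)$ with $\xi\ne0$, and $\delta\ge0$, let $\Gamma_\delta(u,\theta)$ be the compact set of those $\omega\in\T^m$ for which there is $u'\in X$ satisfying
$$
S(u',\omega)=u,\qquad |\kappa+D_\omega S(u',\omega)^*\xi|\le\delta|\xi|.
$$
\begin{description}\sl
\item[Non-degeneracy.] All the sets $\Gamma_0(u,\theta)$ have zero Lebesgue measure.
\item[Mixing for independent noise.] There is $\mu_\infty\in\PP(X)$ such that, if the~$\eta_k$ are independent with law~$\ell$, then for any $u\in X$ the trajectory of~\eqref{RDS} satisfies $\DD(u_k)\to\mu_\infty$ weakly.
\end{description}
Non-degeneracy cannot simply be dropped. For $S(u,\omega)=u+\omega$ on~$\T$, independent noise mixes in one step, while~$F_N$ has the first integral $(N-1)u-\omega$. On the other hand, if $S=S_0(u)+\varphi(\omega)$, where $\varphi:\T^m\to\R^d$ is analytic and its image lies in no affine hyperplane, then Non-degeneracy holds, even for $m=1$.

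\begin{theorem}\label{t-fast}
Under these two hypotheses, for any $s>(m+d)/2$ there is~$N_0$ such that~$F_N$ is exponentially mixing for all $N\ge N_0$. As $N\to\infty$, its invariant density converges in~$H^s$ to that of $\ell\otimes\mu_\infty$.
\end{theorem}

\begin{proof}
Let $\Lambda\ge1$ bound the norms of $D_\omega S$, $D_uS$, and $(D_uS)^{-1}$ on $X\times\T^m$.

\smallskip
{\it Step 1: The sets~$\Gamma_\delta$ are small\/}. If $\delta_j\to0$, and $\ell_j\in\PP(\T^m)$ converge weakly to~$\ell$, then
\begin{equation}\label{small}
\sup_{u,\theta}\ell_j\bigl(\Gamma_{\delta_j}(u,\theta)\bigr)\to0.
\end{equation}
Indeed, we can take $|\xi|=1$ and $|\kappa|\le\Lambda+1$, since otherwise the set is empty for large~$j$. If $(u_j,\theta_j)\to(u,\theta)$, then $\Gamma_{\delta_j}(u_j,\theta_j)$ eventually lies in any given neighbourhood of the compact null set $\Gamma_0(u,\theta)$. This set has closed neighbourhoods of arbitrarily small measure, and~\eqref{small} follows.

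\smallskip
{\it Step 2: Hypotheses of Theorem~\ref{t-main}\/}. The pull-back under~$F_N$ is
$$
(\kappa,\xi)\mapsto(N\kappa+D_\omega S^*\xi,\ D_uS^*\xi).
$$
Let $a=3\Lambda/N$ and $N>3\Lambda/2$. If $\theta\ne0$ and $|\kappa|\ge a|\xi|$, then
$$
|\kappa_y^1|\ge\tfrac23N|\kappa|>\Lambda|\kappa|\ge a|\xi_y^1|,
$$
which is Partial hyperbolicity. If $y=(\omega',u')$ is a preimage of $(\omega,u)$ with $\theta_y^1\in\CC$, then $\omega'\in\Gamma_{a\Lambda}(u,(N\kappa,\xi))$, and~$\omega'$ determines~$u'$. Let~$\ell_{N,\omega}$ be the uniform measure on the~$N^m$ solutions of $N\omega'=\omega$. Then
$$
W_1\le\Lambda^{d+2s}\sup_{\omega,u,\theta}\ell_{N,\omega}\bigl(\Gamma_{a\Lambda}(u,\theta)\bigr),
$$
and this tends to zero as $N\to\infty$ by~\eqref{small}. So Theorem~\ref{t-main} applies for large~$N$.

\smallskip
{\it Step 3: Compactness of eigenfunctions\/}. Suppose that, along a sequence $N\to\infty$, we have complex functions~$\rho_N$ supported in~$Z$ such that
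$$
(F_N)_*\rho_N=z_N\rho_N,\qquad|z_N|=1,\qquad\|\rho_N\|_s=1.
$$
Passing to a subsequence, we can assume that $z_N\to z$ and $\rho_N\rightharpoonup\rho$ weakly in~$H^s$. We claim that the convergence is strong, that~$\rho$ does not depend on~$\omega$, and that $P_*\rho=z\rho$. Here $P_*=\int S(\cdot,\omega)_*\,\ell(\dd\omega)$ is the Markov operator for independent noise.

Take a smooth function $\chi(u)\in[0,1]$ supported in~$X$ and equal to~$1$ on $S(X\times\T^m)$. Let $G(\omega,u)=(\omega,S(u,\omega))$ and $\GG\rho=G_*(\chi\rho)$. Then
\begin{equation}\label{eig}
z_N\rho_N=E_N\GG\rho_N,\qquad\text{where}\quad\widehat{E_Ng}(\kappa,\xi)=\hat g(N\kappa,\xi).
\end{equation}
Let~$E_\infty$ be the averaging in~$\omega$. The operators~$E_N$ are contractions of~$H^s$ and converge strongly to~$E_\infty$. Since $s>0$, we can pass to the limit in each Fourier coefficient of~\eqref{eig}, and we get $z\rho=E_\infty\GG\rho$. Thus~$\rho$ does not depend on~$\omega$, and $P_*\rho=z\rho$. The differences $r_N=\rho_N-\rho$ tend weakly to zero and satisfy $z_Nr_N=E_N\GG r_N+o(1)$ in~$H^s$.

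Fix a small $\delta>0$. Let $b(\theta)\in[0,1]$ be smooth and homogeneous of degree zero for $\theta\ne0$, equal to~$1$ for $|\kappa|\le\delta|\xi|$, and equal to~$0$ for $|\kappa|\ge2\delta|\xi|$; we put $b(0)=1$ and $B=b(D)$. At the frequencies where $b\ne1$ we have $|\kappa|\ge1$ and $|\kappa|>\delta|\xi|$, whence $\langle(\kappa,\xi)\rangle\le C_\delta N^{-1}\langle(N\kappa,\xi)\rangle$. Therefore the norm of $(I-B)E_N$ in~$H^s$ tends to zero, and so does $(I-B)r_N$. Consequently,
\begin{equation}\label{rN}
\|r_N\|_s\le\|g_N\|_0+o(1),\qquad g_N:=J_NQ\langle D\rangle^sr_N,
\end{equation}
where $Q=\langle D\rangle^s\GG B\langle D\rangle^{-s}$, and~$J_N$ is the orthogonal projection to the frequencies $\kappa\in N\Z^m$. The projections~$J_N$ converge strongly, so $g_N\rightharpoonup0$ in~$L^2$.

By Theorem~\ref{t-app}(a), $A=QQ^*$ is a pseudodifferential operator of order zero. Its principal symbol at $(\omega,u,\theta)$ is bounded by a constant~$C$ independent of~$\delta$, and it vanishes unless $\xi\ne0$ and $\omega\in\Gamma_{2\Lambda\delta}(u,\theta)$. The function~$g_N$ is invariant under the translations of~$\omega$ by $\frac{2\pi}N\Z^m$. Hence
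$$
\|Q^*g_N\|_0^2=(A_Ng_N,g_N),
$$
where~$A_N$ is the average of the conjugates of~$A$ by these translations. The conjugates depend continuously on the translation in the operator norm. So~$A_N$ converges in norm to the average~$\bar A$ over all translations of~$\T^m$. The principal symbol of~$\bar A$ is at most $C\sup\ell(\Gamma_{2\Lambda\delta})$, which is less than~$\frac14$ for small~$\delta$ by~\eqref{small}. Since $g_N\rightharpoonup0$, inequality~\eqref{garding} gives $\|Q^*g_N\|_0\le\frac12\|g_N\|_0+o(1)$. Thus,
$$
\|g_N\|_0^2=\bigl(\langle D\rangle^sr_N,Q^*g_N\bigr)\le\tfrac12\|r_N\|_s\|g_N\|_0+o(1).
$$
Together with~\eqref{rN}, this shows that $g_N\to0$ and $r_N\to0$.

\smallskip
{\it Step 4: Conclusion\/}. If $q>1$, then~$(F_N)_*$ has an eigenfunction of zero mean in the complex span of $\rho_1,\dots,\rho_q$, with an eigenvalue of modulus~$1$. If this happened for infinitely many~$N$, Step~3 would give a function $\rho\ne0$ of zero mean with $P_*^k\rho=z^k\rho$ and $|z|=1$. But the mixing hypothesis implies that $P_*^k\rho\to0$ weakly. Hence $q=1$ for large~$N$. Finally, apply Step~3 to the invariant densities normalised in~$H^s$. Every limit is a non-zero, non-negative fixed point of~$P_*$, hence a positive multiple of~$\mu_\infty$. This proves the last assertion.
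\end{proof}

\begin{corollary}\label{c-KS}
Let $S:\R^d\times\R^m\to\R^d$ be smooth, and let $X\ni0$ be a compact set. Suppose that $S(0,0)=0$, that $S(X\times[-1,1]^m)\subset\Int X$, and that the trajectories of~\eqref{RDS} with $\eta_k\equiv0$ tend to zero uniformly on~$X$. Assume one of the following conditions:
\begin{itemize}
\item[\bf(i)] $S$ is analytic, each $S(\cdot,\eta)$ is a diffeomorphism of~$\R^d$, and $D_\eta S(u,0)$ is surjective for all $u\in\R^d$;
\item[\bf(ii)] $m=d$ and $S(u,\eta)=S_0(u)+\eta$, where~$S_0$ is a diffeomorphism onto its image.
\end{itemize}
Then, for large~$N$, system~\eqref{RDS} with $\eta_k=(\sin N^{k-1}\omega_1,\dots,\sin N^{k-1}\omega_m)$ is exponentially mixing.
\end{corollary}

Case~(ii) covers the kicked differential equations of~\cite[Section~1.3]{KS26} with smooth vector fields.

\begin{proof}
Put $\varphi(\omega)=(\sin\omega_1,\dots,\sin\omega_m)$. The law $\varphi_*\ell$ has a density bounded from below near zero, $D_\eta S(0,0)$ is surjective, and $D_uS(0,0)$ is invertible. So the system with independent noise is mixing by~\cite[Theorem~1.2]{KS26}. The set $\Gamma_0(u,\theta)$ lies in a level set of the map
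$$
\omega\mapsto D\varphi(\omega)^*D_\eta S(u',\varphi(\omega))^*\xi,
$$
where~$u'$ solves $S(u',\varphi(\omega))=u$; in case~(ii), this map is just $D\varphi(\omega)^*\xi$. In both cases it is analytic on~$\T^m$. It vanishes at $(\frac\pi2,\dots,\frac\pi2)$ but not at~$0$, so its level sets have measure zero.
\end{proof}

\section{Proof of Theorem~\ref{t-main}}\label{s2}

\subsection*{Functional spaces}
By Proposition~\ref{p-open}, the hypotheses hold on a compact neighbourhood $Z'=\T^m\times X'$ of~$Z$ such that $F(Z')\subset Z$; from now on, $W_n$ refers to~$Z'$. Take a smooth function $\chi:M\to[0,1]$ supported in~$Z'$ and equal to~$1$ on~$Z$, and set $\LL\rho=F_*(\chi\rho)$. Then $\LL^n\rho=F_*^n(\chi\rho)$. The operator~$\LL$ is a positive contraction of~$L^1(M)$, and it coincides with~$F_*$ on measures carried by~$Z$.

By compactness, there are $a_0\in(0,a)$ and $\lambda_0>1$ such that, for $y\in Z'$, $n\ge1$, and $\theta\ne0$,
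\begin{equation}\label{cone}
|\kappa|\ge a_0|\xi|\quad\Longrightarrow\quad|\kappa_y^n|>a|\xi_y^n|,\quad|\kappa_y^n|\ge\lambda_0^n|\kappa|.
\end{equation}
Choose a function $b(\theta)\in[0,1]$, smooth and homogeneous of degree zero for $\theta\ne0$, such that, away from the origin,
$$
\supp b\subset\{|\kappa|>a_0|\xi|\},\qquad\supp(1-b)\subset\{|\kappa|<a|\xi|\}.
$$
Put $b(0)=0$ and $B=b(D)$. For a number $\sigma>s$ to be chosen below, let~$\HH_\pm$ be the Hilbert space of distributions on~$M$ with the norm
$$
\|\rho\|_{\HH_\pm}^2=\|\rho\|_{\pm s}^2+\|B\rho\|_\sigma^2.
$$
These are weighted $\ell^2$-spaces of Fourier coefficients, so~$C^\infty(M)$ is dense in both.

\subsection*{Quasi-compactness}
\begin{lemma}\label{l-qc}
If~$\sigma$ is large enough, then~$\LL$ is bounded on~$\HH_\pm$, and its essential spectral radius is less than~$1$.
\end{lemma}

\begin{proof}
Let $t=\pm s$. For any $n\ge1$,
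\begin{equation}\label{four}
\|\LL^n\rho\|_{\HH_\pm}\le\|\LL^n(I-B)\rho\|_t+\|\LL^nB\rho\|_t+\|B\LL^nB\rho\|_\sigma+\|B\LL^n(I-B)\rho\|_\sigma.
\end{equation}
By~\eqref{cone} and Theorem~\ref{t-app}(c), the operator $B\LL^n(I-B)$ is smoothing. Since~$\LL$ is bounded on every Sobolev space, it is bounded on~$\HH_\pm$.

Using the submultiplicativity of~$W_n$, fix~$n$ such that
$$
(1+a^2)^sW_n<10^{-2},\qquad\lambda_0^n\ge2(1+a_0^{-2})^{1/2}.
$$
We apply Theorem~\ref{t-app}(b) with $\Phi=F^n$ and a number $L>s$.

For the first term on the right-hand side of~\eqref{four}, only the preimages with $\theta_y^n\in\CC$ contribute to the symbol~\eqref{symbol}, and then $\theta\in\CC$ as well. On~$\CC$ we have $|\xi|\le|\theta|\le(1+a^2)^{1/2}|\xi|$, so the symbol is at most $(1+a^2)^sW_n$. Hence this term does not exceed $\frac1{10}\|\rho\|_t+C\|\rho\|_{-L}$.

For the third term, we apply the operator $B\LL^n$ to~$B\rho$. If $\theta\in\supp b$, then $|\theta_y^n|\ge2|\theta|$ by~\eqref{cone}. So the symbol is at most $C_n4^{-\sigma}$, where~$C_n$ does not depend on~$\sigma$. We fix~$\sigma$ so that this is less than~$10^{-2}$. The third term is then at most $\frac1{10}\|B\rho\|_\sigma+C\|\rho\|_{-L}$.

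The second term is at most $C\|B\rho\|_t$. Since $t<\sigma$, interpolation bounds it by $\frac1{10}\|B\rho\|_\sigma+C\|\rho\|_{-L}$. Altogether,
$$
\|\LL^n\rho\|_{\HH_\pm}\le\tfrac3{10}\|\rho\|_{\HH_\pm}+C\|\rho\|_{-L}.
$$
If~$\rho$ has only frequencies $|\theta|>R$, with~$R$ large, the right-hand side is at most $\frac12\|\rho\|_{\HH_\pm}$. So~$\LL^n$ is the sum of an operator of finite rank and an operator of norm at most~$\frac12$.
\end{proof}

\subsection*{Peripheral spectrum}
Let~$\Pi_\pm$ be the spectral projection of~$\LL$ in~$\HH_\pm$ corresponding to the set $\{|z|\ge1\}$. By Lemma~\ref{l-qc}, its range~$E_\pm$ is finite-dimensional, and there are $C,\gamma>0$ such that
\begin{equation}\label{gap}
\|\LL^k(I-\Pi_\pm)\rho\|_{\HH_\pm}\le Ce^{-\gamma k}\|\rho\|_{\HH_\pm}.
\end{equation}
By density, $E_\pm=\Pi_\pm(C^\infty)$. For smooth~$\rho$, the sequence~$\LL^k\rho$ is bounded in $L^1\subset H^{-s}$. Hence the powers of~$\LL$ are bounded on~$E_\pm$, so~$\LL$ is diagonalisable there, with eigenvalues of modulus~$1$.

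Choose $k_j\to\infty$ such that $z^{k_j}\to1$ for all these eigenvalues. Then $\LL^{k_j}\to\Pi_\pm$ in the operator norm of~$\HH_\pm$. It follows that $\Pi_+=\Pi_-=:\Pi$ on~$C^\infty$, and that $E_-=E_+=:E$ is contained in~$H^s$. As a limit of positive contractions, $\Pi$ extends to a positive contractive projection of~$L^1$ onto~$E$, which commutes with~$\LL$.

If $\rho\in E$ is real, then $|\rho|\le\Pi|\rho|$ and $\int\Pi|\rho|\le\int|\rho|$, so $|\rho|=\Pi|\rho|\in E$. Thus the real functions in~$E$ form a finite-dimensional vector lattice. Such a lattice has a basis $\rho_1,\dots,\rho_q$ of non-negative functions with pairwise products equal to zero, which we normalise to have integral~$1$. The restriction of~$\LL$ to~$E$ and its inverse $\lim\LL^{k_j-1}$ are both positive $L^1$-contractions. Therefore~$\LL$ permutes the functions~$\rho_i$. They belong to the range of~$\LL$, so they are supported in~$Z$, where $\LL=F_*$.

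\subsection*{Completion of the proof}
Let $\nu=\nu_0\otimes\delta_u$ be as in~(a). Its Fourier coefficients are bounded and decay faster than any power of~$|\kappa|$, uniformly in~$\xi$ and~$u$. Since $s>(m+d)/2$ and $|\theta|\le C|\kappa|$ on $\supp b$, the norm of~$\nu$ in~$\HH_-$ is bounded uniformly in~$u$. The element $\bar\nu=\Pi_-\nu$ is the limit of the probability measures~$F_*^{k_j}\nu$. Hence $q\ge1$, and~$\bar\nu$ is a convex combination of the~$\rho_i$. By~\eqref{gap},
$$
\|F_*^k\nu-F_*^k\bar\nu\|_{-s}\le Ce^{-\gamma k}.
$$
Mollifying a Lipschitz test function at a scale~$\delta$, we bound the dual-Lipschitz distance by $C(\delta+\delta^{-s}e^{-\gamma k})$. Optimising in~$\delta$ gives~\eqref{conv-L}, with a smaller~$\gamma$.

For~(b), put $\bar\nu=\Pi\rho$. For any smooth~$\rho'$, inequality~\eqref{gap} in $\HH_+\subset L^1$ gives
$$
\|\LL^k(\rho-\Pi\rho)\|_{L^1}\le2\|\rho-\rho'\|_{L^1}+Ce^{-\gamma k}\|\rho'\|_\sigma.
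$$
So the left-hand side tends to zero, and~$\bar\nu$ is a probability measure. If $\rho\in H^\beta$, let~$\rho'$ be the part of~$\rho$ with frequencies $|\theta|\le R$. The right-hand side is then at most $C(R^{-\beta}+R^\sigma e^{-\gamma k})\|\rho\|_\beta$, and the choice $R=e^{\gamma k/(\sigma+\beta)}$ gives~\eqref{conv-var}. \qed

\section{Slow systems driven by an expanding map}\label{s3}
We now fix the noise and slow down the system, which is allowed to act back on the noise. Consider the map\footnote{The function~$v$ may also depend smoothly on~$\e$. The hypotheses are then imposed at $\e=0$, and the proof is the same.}
\begin{equation}\label{slow}
F_\e(\omega,u)=\bigl(f(\omega,u),\ u+\e v(\omega,u)\bigr),
\end{equation}
where~$f$ and~$v$ are smooth near~$Z$, and $F_\e(Z)\subset\Int Z$ for small $\e>0$. We write $f_u=f(\cdot,u)$ and $v_u=v(\cdot,u)$, and assume that $|Df_u(\omega)^*\kappa|\ge\lambda|\kappa|$ with $\lambda>1$.

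We shall use the following classical facts about expanding maps of the torus; see, e.g., \cite{Bal00}. The preimages of any point are dense. The map~$f_u$ has a smooth invariant density~$\varrho_u$, bounded from above and away from zero uniformly in~$u$. Up to a factor, this is the only continuous function fixed by~$(f_u)_*$. The eigenvalues of the action of~$f_u$ on $H^1(\T^m;\R)$ have modulus greater than~$1$.

\begin{description}\sl
\item[Non-degenerate diffusion.] For any $u\in X$ and $\xi\ne0$, the function $\langle\xi,v_u\rangle$ is not of the form $g\circ f_u-g+{\rm const}$ with $g\in C^1(\T^m)$.
\item[Controllability.] For any $u\in X$ and $\xi\ne0$, there is a periodic orbit of~$f_u$ on which the average of $\langle\xi,v_u\rangle$ is positive.
\end{description}
The first condition is the usual criterion for the Green--Kubo matrix of~$v_u$ to be positive definite. The second implies the first, as one sees by applying it to~$\pm\xi$. It is well known that they are equivalent if $\int v_u\varrho_u=0$ for all~$u$, which is the regime of deterministic homogenisation.

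\begin{theorem}\label{t-slow}
For any $s>(m+d)/2+2$, the following holds for all sufficiently small $\e>0$.
\begin{itemize}
\item[\bf(a)] Under the Non-degenerate diffusion hypothesis, $F_\e$ satisfies the conclusions of Theorem~\ref{t-main}.
\item[\bf(b)] If $X=Y$ is a torus and Controllability holds, then~$F_\e$ is exponentially mixing, and its invariant density is strictly positive.
\end{itemize}
\end{theorem}

\begin{proof}
{\it Step 1: Rescaling\/}. Given $u\in X$, we write the slow variable as $u+\e w$. Then~\eqref{slow} becomes
$$
\Phi_{\e,u}(\omega,w)=\bigl(f(\omega,u+\e w),\ w+v(\omega,u+\e w)\bigr).
$$
On bounded subsets of $\T^m\times\R^d$, this family is smooth in $(\e,u)$ up to $\e=0$. From now on, $\xi$ is dual to~$w$. The pull-back under~$\Phi_{0,u}$ is
$$
(\kappa,\xi)\mapsto(Df_u^*\kappa+Dv_u^*\xi,\ \xi).
$$
Choose~$a$ so large that $\lambda_1:=\lambda-a^{-1}\sup\|Dv_u\|>1$. If $|\kappa|\ge a|\xi|$, then $|\kappa_y^1|\ge\lambda_1|\kappa|$. So Partial hyperbolicity holds for~$\Phi_{0,u}$ and, by continuity, for~$F_\e$ with small~$\e$.

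We shall twice use the following remark. Let $\tau=\langle\xi,v_u\rangle$ with $\xi\ne0$. Then there is no continuous closed $1$-form~$G$ on~$\T^m$ such that
\begin{equation}\label{form}
f_u^*G-G=\dd\tau.
\end{equation}
Indeed, the cohomology class of~$G$ would be fixed by~$f_u^*$, and hence zero. Thus $G=\dd g$ and $\tau=g\circ f_u-g+{\rm const}$, which is excluded.

\smallskip
{\it Step 2: Transversality\/}. Let~$W_n^0$ be the supremum over $u\in X$ of the quantity~\eqref{Wn} for~$\Phi_{0,u}$, with $Z=\T^m\times\R^d$. It does not depend on~$s$, because $\xi_y^n=\xi$. We claim that
\begin{equation}\label{W0}
W_n^0\le Ce^{-cn},\qquad c>0.
\end{equation}
Let~$K_n$ be the set of triples $(u,\omega,\theta)$ with $\theta\in\CC$ and $|\xi|=1$ such that $\theta_y^n\in\CC$ for {\it all\/} $y\in f_u^{-n}(\omega)$. These sets are compact and decreasing. We first show that one of them is empty.

Otherwise they have a common point $(u,\omega,\theta)$. Put $f=f_u$ and $\tau=\langle\xi,v_u\rangle$. For any backward orbit $\omega=y_0,y_1,y_2,\dots$ we have
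$$
\kappa_{y_n}^n=Df^n(y_n)^*\Bigl(\kappa+\sum_{j=1}^n\bigl(Df^j(y_j)^*\bigr)^{-1}\nabla\tau(y_j)\Bigr).
$$
The left-hand side is bounded, so the sum of the series
\begin{equation}\label{series}
G(y_0,y_1,\dots)=\sum_{j=1}^\infty\bigl(Df^j(y_j)^*\bigr)^{-1}\nabla\tau(y_j)
\end{equation}
equals~$-\kappa$ for every backward orbit of~$\omega$. Let~$\Omega$ be the set of points~$y_0$ for which~\eqref{series} does not depend on the backward orbit. It is closed, since the series converges uniformly along local inverse branches. It contains the preimages of its points, since
$$
Df(y_1)^*G(y_0,y_1,\dots)=\nabla\tau(y_1)+G(y_1,y_2,\dots).
$$
As $\omega\in\Omega$, we get $\Omega=\T^m$. Then~$G$ is a continuous $1$-form satisfying~\eqref{form}. It is closed, being locally a uniform limit of gradients. This contradicts Step~1.

So $K_{n_0}=\varnothing$ for some~$n_0$. Consider the Markov chain that moves from~$\omega$ to a preimage~$y$ with probability $\varrho_u(y)/(\varrho_u(\omega)|\det Df_u(y)|)$. These probabilities are bounded from below by some $p>0$. In any~$n_0$ consecutive steps, the pulled-back covector leaves~$\CC$ with probability at least~$p^{n_0}$. The sum in~\eqref{Wn} is at most a constant times the probability of staying in~$\CC$ for~$n$ steps, and~\eqref{W0} follows.

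Fix~$n$ with $W_n^0<1$. The argument of Proposition~\ref{p-open}, applied in coordinates centred at the points~$x_j$, gives $\limsup_{\e\to0}W_n(F_\e)\le W_n^0$. So Theorem~\ref{t-main} applies to~$F_\e$, which proves~(a).

\smallskip
{\it Step 3: Uniform regularity\/}. In the rest of the proof, $X=Y$ is a torus. Let $\rho\in H^s$ be a non-negative invariant density of~$F_\e$, regarded as a periodic function of $(\omega,w)\in\T^m\times\R^d$. We show that, for small~$\e$,
\begin{equation}\label{C2}
\|\rho\|_{C^2}\le C\max\rho,
\end{equation}
with~$C$ independent of~$\e$.

First note that, for the map~$\Phi_{0,u}$ and any $\theta\ne0$,
\begin{equation}\label{iso}
\sum_{y\in f_u^{-n}(\omega)}\frac1{|\det Df_u^n(y)|}\biggl(\frac{|\theta|}{|\theta_y^n|}\biggr)^{2s}\le Ce^{-2c_1n},\qquad c_1>0.
\end{equation}
To see this, let $\theta'=(\kappa',\xi)$ be the pull-back after $j=[n/2]$ steps. If $\theta'\in\CC$, then $|\theta|\le C|\xi|\le C|\theta_y^n|$, and the total weight of such~$y$ is at most~$CW_j^0$. If $\theta'\notin\CC$, then $|\theta|\le C|\kappa'|$ and $|\theta_y^n|\ge\lambda_1^{n-j}|\kappa'|$, while the total weight of all preimages is bounded. This gives~\eqref{iso}. For fixed~$n$ and small~$\e$, the same bound, with a doubled constant, holds for~$\Phi_{\e,u}$ by continuity.

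Take $\psi\in C_0^\infty(\R^d)$ with $0\le\psi\le1$ and $\sum_{l\in\Z^d}\psi(w-l)=1$, and put
$$
\mathcal N=\sup_{w_0\in\R^d}\|\psi(\cdot-w_0)\rho\|_s<\infty.
$$
Given~$w_0$, we centre the coordinates at it, so that $w_0=0$, and write $\Phi=\Phi_{\e,u}$. The function $\chi=\psi\circ\Phi^n$ is supported in $\{|w|\le Cn\}$. By invariance,
$$
\psi\rho=\Phi^n_*(\chi\tilde\rho),\qquad\tilde\rho=\sum_{|l|\le C'n}\psi(\cdot-l)\rho.
$$
Theorem~\ref{t-app}(b) and~\eqref{iso} now give, for $\e\le\e(n)$,
$$
\mathcal N\le Cn^de^{-c_1n}\mathcal N+C_n\max\rho,
$$
where~$C$ and~$C_n$ do not depend on~$\e$, and~$C$ does not depend on~$n$. Choosing~$n$ large and using the Sobolev embedding, we obtain~\eqref{C2}.

\smallskip
{\it Step 4: A Liouville theorem\/}. Let~$h$ be a $C^1$ function on $\T^m\times\R^d$, bounded together with its gradient, such that $(\Phi_{0,u})_*h=h$. We claim that~$h$ is a multiple of~$\varrho_u(\omega)$.

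The Fourier transform in~$w$ turns $(\Phi_{0,u})_*$ into the operators
$$
L_\xi\varphi=(f_u)_*\bigl(e^{-i\langle\xi,v_u\rangle}\varphi\bigr),\qquad\varphi\in C^1(\T^m).
$$
They satisfy the Lasota--Yorke inequality $\|L_\xi^n\varphi\|_{C^1}\le C\lambda^{-n}\|\varphi\|_{C^1}+C_\xi\|\varphi\|_{C^0}$. So either the spectral radius of~$L_\xi$ is less than~$1$, or $L_\xi\varphi=z\varphi$ with $|z|=1$ and $\varphi\ne0$. In the latter case $|\varphi|\le(f_u)_*|\varphi|$, and integration shows that equality holds. Then~$|\varphi|$ is a multiple of~$\varrho_u$, and $g=\varphi/|\varphi|$ satisfies $e^{-i\langle\xi,v_u\rangle}g=z\,g\circ f_u$. The form $G=i\,\dd g/g$ therefore solves~\eqref{form}, which is impossible for $\xi\ne0$. Hence~$\|L_\xi^n\|$ decays exponentially, uniformly on compact subsets of $\R^d\setminus\{0\}$. The same is true of each derivative of~$L_\xi^n$ in~$\xi$, by the Leibniz rule.

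Let~$\phi(w)$ be a function with $\hat\phi\in C_0^\infty(\R^d\setminus\{0\})$. Convolving in~$w$, we have
$$
\phi*h=(\Phi_{0,u})^n_*(\phi*h)=\mathcal K_n*h,\qquad
\mathcal K_n(w)=(2\pi)^{-d}\int e^{i\langle\xi,w\rangle}\hat\phi(\xi)L_\xi^n\,\dd\xi.
$$
Integrating by parts $d+1$ times, we see that $\int\|\mathcal K_n(w)\|\,\dd w\to0$. So $\phi*h=0$, and the Fourier transform of~$h$ in~$w$ is supported at the origin. Being bounded, $h$ does not depend on~$w$. It is then fixed by~$(f_u)_*$, and the claim follows.

\smallskip
{\it Step 5: Conclusion\/}. Given~$u$, $\omega$, and a unit vector~$\xi$, consider the backward orbit of~$\omega$ that shadows the periodic orbit provided by Controllability. The sums of $\langle\xi,v_u\rangle$ along it tend to~$+\infty$. By compactness and continuity, there is~$C_0$ with the following property: for small~$\e$ and any unit vector~$\xi$, every point $(\omega,w)$ has a preimage $(\omega',w')$ under some iterate of~$\Phi_{\e,u}$ such that
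$$
\langle\xi,w-w'\rangle>1,\qquad|w-w'|\le C_0.
$$
If $|w|\ge R:=C_0^2+1$, then the choice $\xi=w/|w|$ gives $|w'|^2\le|w|^2-1$. Thus every point has an iterated preimage in the set $\Sigma=\T^m\times\{|w|\le R\}$.

Suppose that~(b) fails along a sequence $\e_j\to0$. Let~$\rho^j$ be the sum of the densities~$\rho_i$ over one cycle of the permutation for~$F_{\e_j}$, normalised so that its maximum is~$1$. Centre the coordinates at a point~$u_j$ where the maximum is attained. By~\eqref{C2}, along a subsequence, $u_j\to u$ and $\rho^j\to h$ in~$C^1_{\rm loc}$. The limit is non-zero and satisfies the assumptions of Step~4, so it is a positive multiple of~$\varrho_u$. Hence $\rho^j>0$ on~$\Sigma$ for large~$j$.

By~\eqref{forward}, the set $\{\rho^j>0\}$ is forward invariant, so it is the whole of~$M$. Since~$M$ is connected and the non-empty open sets~$U_i$ are disjoint, we get $q=1$ and $\rho_1>0$. This contradiction completes the proof.
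\end{proof}

\section{Appendix: image of distributions under local diffeomorphisms}
We use the standard calculus of classical pseudodifferential operators~\cite[Section~18.1]{Hor85}: composition, adjoints, Sobolev continuity, and invariance under diffeomorphisms. We also use the following consequence of G{\aa}rding's inequality. If~$A$ has order zero and principal symbol~$\sigma_A$, and~$P_R$ is the projection to the frequencies $|\theta|>R$, then
\begin{equation}\label{garding}
\limsup_{R\to\infty}\|P_RAP_R\|_{L^2\to L^2}\le\sup|\sigma_A|.
\end{equation}
All the constants in these results depend on finitely many seminorms of the symbols.

Let~$\Phi$ be a smooth local diffeomorphism from an open subset of $M=\T^m\times Y$ to~$M$. Let~$\chi$ be a smooth real function with compact support in that subset, and put $\LL\rho=\Phi_*(\chi\rho)$. This operator is bounded on every~$H^t$. Let $B_i=b_i(D)$, $i=1,2$, where the~$b_i$ are real, smooth, and homogeneous of degree zero for $\theta\ne0$; if $Y=\R^d$, we take $b_i\equiv1$. The computation below is the one used in~\cite{Fau11}.

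\begin{theorem}\label{t-app}
Let $t\in\R$ and $Q=\langle D\rangle^tB_1\LL B_2\langle D\rangle^{-t}$.
\begin{itemize}
\item[\bf(a)] $QQ^*$ is a pseudodifferential operator of order zero with principal symbol
\begin{equation}\label{symbol}
\sum_{y\in\Phi^{-1}(x)}\frac{\chi(y)^2}{|\det D\Phi(y)|}\,b_1(\theta)^2\,b_2\bigl(D\Phi(y)^*\theta\bigr)^2\biggl(\frac{|\theta|}{|D\Phi(y)^*\theta|}\biggr)^{2t}.
\end{equation}
\item[\bf(b)] If the supremum of~\eqref{symbol} is less than~$K^2$, then for any $L\ge0$
$$
\|B_1\LL B_2\rho\|_t\le K\|\rho\|_t+C\|\rho\|_{-L}.
$$
The constant~$C$ can be chosen uniformly when $(\Phi,\chi)$ ranges over a $C^\infty$-compact family, with supports in a fixed compact set, on which that supremum is less than~$K^2$.
\item[\bf(c)] If $D\Phi(y)^*\theta\notin\supp b_2$ for all $y\in\supp\chi$ and all non-zero $\theta\in\supp b_1$, then $B_1\LL B_2$ maps any Sobolev space continuously into any other.
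\end{itemize}
\end{theorem}

\begin{proof}
The adjoint of~$\LL$ is $\LL^*\varphi=\chi\cdot(\varphi\circ\Phi)$. Put $A=B_2^2\langle D\rangle^{-2t}$. Write $\chi=\sum_i\chi_i$, where the supports are so small that~$\Phi$ is injective near $\supp\chi_i\cup\supp\chi_j$ whenever these two sets meet. If they do not meet, the operator $\chi_iA\chi_j$ is smoothing. If they meet, its contribution to $\LL A\LL^*$ is obtained from it by a change of variables and multiplication by a Jacobian. Hence $\LL A\LL^*$ is pseudodifferential, with principal symbol
$$
\sum_{y\in\Phi^{-1}(x)}\chi(y)^2\,|\det D\Phi(y)|^{-1}\,\sigma_A\bigl(y,D\Phi(y)^*\theta\bigr).
$$
Composing with $\langle D\rangle^tB_1$ on both sides, we obtain~(a).

By~\eqref{garding}, we have $\|P_RQ\|^2=\|P_RQQ^*P_R\|\le K^2$ for large~$R$. Since~$Q$ is bounded on every Sobolev space, the operator $(I-P_R)Q$ is bounded from any of them to~$L^2$. This proves~(b).

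Under the hypothesis of~(c), all the terms in the symbol expansion of~$QQ^*$ vanish, so~$QQ^*$ is smoothing. Then $\|Q^*g\|_0^2=(QQ^*g,g)\le C_L\|g\|_{-L}^2$ for every~$L$, that is, $Q$ maps~$L^2$ to~$H^L$. As~$t$ is arbitrary, (c) follows.
\end{proof}

\end{document}
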